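\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\ov}{\overline}
\newcommand{\ah}{\hat{h}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\tor}{\mathrm{tor}}
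\newcommand{\adeg}{\widehat{\operatorname{deg}}}
\newcommand{\avol}{\widehat{\operatorname{vol}}{}}
\newcommand{\rank}{\operatorname{rk}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Higher volumes and nefness of adelic divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Moriwaki's characterization of nef adelic arithmetic divisors from curves to smooth projective varieties of any dimension, with no semipositivity assumption on the Green functions. We also extend the continuity of the volume function to all cohomological degrees, and refine the generalized Hodge index theorem to an identity valid for every integrable adelic divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

On an arithmetic surface, the difference between the volume and the self-intersection number of a big divisor detects whether the divisor is nef. In higher dimension this difference turns out to be an alternating sum of non-negative invariants, which may cancel. We construct these invariants and show that together they detect nefness.

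\subsection{Volumes and nefness}

Let $X$ be a smooth, projective and geometrically integral variety of dimension $d\geq 1$ over a number field $K$. By an \emph{adelic divisor} $\ov D=(D,g)$ we mean an adelic arithmetic $\RR$-Cartier divisor of $C^0$-type on $X$. Among the main results of Moriwaki \cite{Mo} are the following.
\begin{enumerate}
\item (Continuity) The volume function $\avol$ is continuous \cite[Theorem~5.2.1]{Mo}.
\item (Generalized Hodge index theorem) If $\ov D$ is relatively nef, then $\adeg(\ov D^{d+1})=\avol_\chi(\ov D)\leq\avol(\ov D)$, with equality if $\ov D$ is nef \cite[Theorem~5.3.2]{Mo}.
\item (Numerical characterization) If $d=1$, an integrable $\ov D$ is nef if and only if it is pseudo-effective and $\adeg(\ov D^2)=\avol(\ov D)$ \cite[Theorem~7.4.1]{Mo}.
\end{enumerate}
For $d\geq2$, analogues of (3) are due to Ikoma \cite{Ik} and Balla\"y \cite{Ba}, for $\ov D$ relatively nef and $D$ big; see \cite{BMPS} for toric varieties. In those analogues relative nefness is a hypothesis, whereas in (3) it is part of the conclusion. It cannot simply be dropped: on $\PP^2$ there is a big integrable $\ov D$ which is not nef and satisfies $\adeg(\ov D^3)=\avol(\ov D)$ (Example~\ref{ex:cancel}).

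\subsection{Higher volumes}

For a Euclidean lattice $E$, set
\[
\ah^0(E):=\log\#\{e\in E\mid \|e\|\leq1\},\qquad \ah^1(E):=\ah^0(E^\vee).
\]
Fix a conjugation invariant K\"ahler metric on $X(\CC)$, and let $\ov L$ be a $C^\infty$-hermitian line bundle on a model $\XXX$ of $X$. The free quotient $H^q_{\fr}$ of $H^q:=H^q(\XXX,L)$ is a Euclidean lattice for the $L^2$-norm of harmonic forms. Let $\mu^q_1\geq\mu^q_2\geq\cdots$ be the reciprocals of the non-zero singular values of $\bar\partial:A^{0,q-1}(L)\to A^{0,q}(L)$. We define
\begin{equation}\label{eq:def}
\ah^q(\ov L):=\ah^0(H^q_{\fr})+\ah^1(H^{q-1}_{\fr})+\log\#H^q_{\tor}+\tau^q,
\qquad \tau^q:=\sum\nolimits_i\log^+\mu^q_i .
\end{equation}
These numbers are non-negative, and vanish unless $0\leq q\leq d+1$. The definition is modelled on the arithmetic Betti numbers of Gillet and Soul\'e (cf.\ \cite{GS2}, \cite[Chapter~VIII]{SABK}), with the regularized determinant replaced by the contribution of the small eigenvalues. The role of those eigenvalues for metrics of indefinite curvature was pointed out by Berman \cite{Be}.

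Let $\mathfrak B$ be the Banach space of germs of bounded real functions of $t\to\infty$, modulo those tending to $0$, with the norm $\limsup_{t\to\infty}|\cdot|$. We identify $\RR$ with the constants in $\mathfrak B$.

\subsection{Main results}

The first two theorems extend (1) and (2).

\begin{Theorem}[Continuity of the higher volumes]\label{thm:cont}
For each $q$, there is a unique map $b^q$ from the space of integrable adelic divisors to $\mathfrak B$ with the following properties:
\begin{enumerate}
\item For a $C^\infty$-hermitian line bundle $\ov L$ on a model, $b^q(\ov L)$ is the class of
\[
t\longmapsto \frac{\ah^q(\lfloor t\rfloor\ov L)}{t^{d+1}/(d+1)!}.
\]
\item $b^q(a\ov D)(t)=a^{d+1}b^q(\ov D)(at)$ for $a\in\RR_{>0}$.
\item Let $\ov A,\ov B,\ov A',\ov B',\ov E$ be nef, and let $\ov T$ be their sum. Set $\ov D=\ov A-\ov B$ and $\ov D'=\ov A'-\ov B'$. If $\ov E\pm(\ov D-\ov D')$ are pseudo-effective, then
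\[
\|b^q(\ov D)-b^q(\ov D')\|\leq C_d\,\adeg(\ov T^d\cdot\ov E),
\]
where $C_d$ depends only on $d$.
\end{enumerate}
Moreover, $b^0=\avol$.
\end{Theorem}

We call $\avol^q(\ov D):=\|b^q(\ov D)\|$ the \emph{$q$-th volume} of $\ov D$. It is homogeneous of degree $d+1$, and locally Lipschitz on finite dimensional subspaces. It is the arithmetic counterpart of K\"uronya's asymptotic cohomological function \cite{Ku}.

\begin{Theorem}[Hodge index formula]\label{thm:hodge}
For every integrable $\ov D$,
\[
\adeg(\ov D^{d+1})=\avol(\ov D)+\sum_{q=1}^{d+1}(-1)^qb^q(\ov D)
\quad\text{and}\quad b^q(\ov D)=b^{d+1-q}(-\ov D).
\]
We have $b^q(\ov D)=0$ for $q\geq2$ if $\ov D$ is relatively nef, and for $q\geq1$ if $\ov D$ is nef.
\end{Theorem}

A criterion given by the vanishing of continuous invariants describes a closed cone. We therefore call $\ov D$ \emph{weakly nef} if $\ov D+\ov A$ is nef for every ample divisor $\ov A$ on every model. Nefness is defined by such a limit in \cite{CM} and \cite{YZ}. A weakly nef $\ov D$ is nef if $D$ is ample or if $\ov D$ comes from a model (Lemma~\ref{lem:weak}). The next two theorems extend (3) to all dimensions.

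\begin{Theorem}[Cohomological characterization of nefness]\label{thm:coh}
Let $\ov D$ be integrable. Assume that $\ov D$ is big, or that $D$ is nef and big. Then $\ov D$ is weakly nef if and only if $\avol^q(\ov D)=0$ for all $q\geq1$.
\end{Theorem}

\begin{Theorem}[Numerical characterization of nefness]\label{thm:num}
For an arbitrary adelic divisor $\ov D$, the following are equivalent:
\begin{enumerate}
\item $\ov D$ is weakly nef.
\item $\ov D$ is integrable, and $\adeg((\ov D+\ov A)^{d+1})=\avol(\ov D+\ov A)$ for every ample divisor $\ov A$ on every model.
\item For any two ample divisors $\ov A_1,\ov A_2$ on any model, $\avol(\ov D+a_1\ov A_1+a_2\ov A_2)$ is a polynomial function of $(a_1,a_2)\in\RR_{>0}^2$.
\end{enumerate}
\end{Theorem}

If $d=1$ and $\deg(D)>0$, then $\avol^2(\ov D)=0$ and $\avol^1(\ov D)=\avol(\ov D)-\adeg(\ov D^2)$, so Theorem~\ref{thm:coh} reduces to Moriwaki's criterion in positive degree. Like that criterion, it involves $\ov D$ alone. By contrast, the geometric ampleness criterion of de~Fernex, K\"uronya and Lazarsfeld \cite{dFKL} requires vanishing for perturbations of the divisor. For $d\geq2$, ``big'' cannot be weakened to ``pseudo-effective'' (Example~\ref{ex:psef}).

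By Theorem~\ref{thm:hodge}, $b^q(\ov D)$ is a constant if $q\in\{0,d+1\}$, if $d=1$, or if $\ov D$ is relatively nef. We have not been able to prove this in general, that is, to replace the upper limit in $\avol^q$ by a limit. This is the reason for working in $\mathfrak B$.

\subsection{Conventions and terminology}

\subsubsection{}
We use the positivity notions of \cite[Subsection~4.4]{Mo}. Models are normal and projective over $O_K$. A \emph{place} is a maximal ideal of $O_K$ or the symbol $\infty$. For a finite place $v$, we write $K_v$, $O_v$ and $\varpi$ for the completion, its valuation ring and a uniformizer, with $|\varpi|^{-1}=\#(O_v/\varpi)$, and we set $X_v=X\otimes_KK_v$. Both $X_\infty$ and $X_\infty^{\an}$ stand for $X(\CC)$.

\subsubsection{}
A \emph{model divisor} is an arithmetic $\RR$-Cartier divisor of $C^\infty$-type on a model. It is \emph{vertical} if its generic fiber is zero. It is a real combination of \emph{integral} ones, that is, of arithmetic Cartier divisors. We regard these as hermitian line bundles by $|1|=e^{-g/2}$. A model divisor is \emph{rational} if a positive integer multiple is integral. It is \emph{ample} if it is a positive combination of integral divisors which are ample in the sense of Zhang \cite{Zh} and have positive curvature. On a fixed model, ampleness is an open condition in each finite dimensional space, and it is preserved by adding nef model divisors (\cite{Zh}, \cite[Subsection~6.2]{MoZ}).

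\subsubsection{}\label{CT:approx}
An integrable $\ov D$ can be written as $\ov A-\ov B$ with $\ov A,\ov B$ nef and $A,B$ ample. By \cite[Proposition~4.4.2]{Mo} and \cite[Theorem~4.6]{MoZ}, there is a finite set $S\ni\infty$ of places with the following property. Set $\ov F=(0,\sum_{v\in S}[v])$. Then for every $\delta>0$ there are nef model divisors $\ov A_\delta,\ov B_\delta$ such that
\[
\ov A\leq\ov A_\delta\leq\ov A+\delta\ov F,\qquad \ov B\leq\ov B_\delta\leq\ov B+\delta\ov F.
\]
We put $\ov D_\delta:=\ov A_\delta-\ov B_\delta$.

\section{Preliminaries}

This section collects the estimates used to construct $b^q$. All objects depend on a large real parameter $t$. The symbols $\approx$ and $\lesssim$ mean equality and inequality up to $O(t^d\log t)$. A linear map is \emph{moderate} if its norm is at most $t^{O(1)}$.

\subsection{Complexes of Euclidean lattices}

Our lattices have rank $O(t^d)$, and $\adeg(E)$ is minus the logarithm of the covolume. By \cite{GS1},
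\begin{equation}\label{eq:RR}
\ah^0(E)-\ah^1(E)\approx\adeg(E).
\end{equation}
Multiplying the norm by $t^{O(1)}$ changes $\ah^0$ by $O(t^d\log t)$ \cite[Lemma~1.3.3]{Mo}. Counting small vectors along the fibers of a moderate homomorphism $f:E\to E'$, we thus get
\begin{equation}\label{eq:sub}
\ah^0(E)\lesssim\ah^0(\ker f)+\ah^0(E').
\end{equation}

For a complex $(C,\dd)$ of Euclidean lattices, we define $\ah^q(C)$ by \eqref{eq:def}, using $\dd$ in place of $\bar\partial$ and the quotient norms on cohomology. We call $C$ \emph{good} if it lives in a fixed finite range of degrees, $\dd$ is moderate, and $\ah^1(C^j)=0$ for all $j$. Let $Z^j\subseteq C^j$ be the lattice of cocycles.

\begin{Lemma}\label{lem:cocycle}
If $C$ is good, then $\ah^q(C)\approx\ah^0(Z^q)+\ah^0(Z^{q-1})-\ah^0(C^{q-1})$.
\end{Lemma}

\begin{proof}
Let $I$ be the saturation of $\dd C^{q-1}$ in $Z^q$, so that $H^q_{\fr}=Z^q/I$. Applying \eqref{eq:sub} to the dual maps, we find first $\ah^1(I)\approx0$ and then $\ah^1(H^q_{\fr})\approx\ah^1(Z^q)$. Hence, by \eqref{eq:RR},
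\[
\ah^0(H^q_{\fr})\approx\ah^0(Z^q)-\adeg(I),\qquad
\ah^1(H^{q-1}_{\fr})\approx\ah^0(Z^{q-1})-\adeg(Z^{q-1}).
\]
Since $\dd$ is moderate, $\tau^q\approx\sum_i\log\mu_i^q$. Comparing covolumes under $C^{q-1}/Z^{q-1}\to I$ gives
\[
\log\#H^q_{\tor}+\tau^q\approx\adeg(I)-\adeg(C^{q-1})+\adeg(Z^{q-1}).
\]
Add the three relations and use $\adeg(C^{q-1})\approx\ah^0(C^{q-1})$.
\end{proof}

\begin{Lemma}\label{lem:inject}
Let $f:C_1\to C_2$ be a moderate and termwise injective map of good complexes. Set $\Delta_j=\ah^0(C_2^j)-\ah^0(C_1^j)$. Then $|\ah^q(C_2)-\ah^q(C_1)|\lesssim\max_j\Delta_j$.
\end{Lemma}

\begin{proof}
The map $Z_2^j\oplus C_1^j\to C_2^j$ given by $(z,c)\mapsto z-f(c)$ has as its kernel the graph of $f$ over $Z_1^j$. Applying \eqref{eq:sub} to this map and to $Z_1^j\to Z_2^j$, we get
\[
0\lesssim\ah^0(Z_2^j)-\ah^0(Z_1^j)\lesssim\Delta_j.
\]
Now use Lemma~\ref{lem:cocycle}.
\end{proof}

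\subsection{Linear families}\label{subsec:linear}

A \emph{linear family} on a model $\XXX$ is a family $\ov L_t=\sum_{i=1}^l n_i(t)\ov G_i$, where the $\ov G_i$ are integral model divisors, $n_i(t)\in\ZZ$, and $n_i(t)/t$ has a limit $a_i$. Its \emph{slope} is $\sum a_i\ov G_i$. Every model divisor is the slope of a linear family.

\begin{Lemma}\label{lem:linear}
Let $\ov L_t$ be a linear family of slope $\ov D$. For $t\gg1$ we have the following:
\begin{enumerate}
\item The Kodaira Laplacian $\square$ of $\ov L_t$ has $O(t^d)$ eigenvalues in $[0,1]$. Holomorphic sections satisfy $\sup(|s|+|\nabla s|)\leq t^{O(1)}\|s\|_{L^2}$.
\item If $\ov D$ is ample, then $H^q(\XXX,L_t)=0$ and $\tau^q=0$ for $q\geq1$. The group $H^0(\XXX,L_t)$ is generated by sections of supremum norm at most $e^{-ct}$, for some $c>0$. Hence $\ah^q(\ov L_t)=0$ for $q\geq1$. Further,
\[
\ah^0(\ov L_t)=\adeg(\ov D^{d+1})\,t^{d+1}/(d+1)!+o(t^{d+1}).
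\]
\item If $\ov D$ is big, then $H^0(\XXX,L_t)$ has a non-zero element of supremum norm at most $1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The Weitzenb\"ock formula reads $2\square=\nabla^*\nabla+O(t)$. Domination by the scalar heat kernel \cite{HSU} gives $\operatorname{Tr}e^{-\square/t}=O(t^d)$, whence the first assertion. The second is Cauchy's inequality on balls of radius $1/t$.

(2) Choose a rational simplicial cone in $\RR^l$ which has $(a_i)$ in its interior and whose generators give ample divisors. Then $\ov L_t=\ov R_t+\sum_j m_j(t)\ov A_j$, where the $\ov A_j$ are integral and ample, $m_j(t)/t$ has a positive limit, and $\ov R_t$ takes finitely many values. The vanishing follows from Serre's theorem and the Bochner--Kodaira--Nakano inequality.

Take finitely many sections of supremum norm $<1$ which generate a multiple of each $A_j$. The module $\bigoplus_{m}H^0(\XXX,R_t+\sum m_jA_j)$ is finite over the ring that they generate. This gives the generators of norm at most $e^{-ct}$. A linear form of norm at most $1$ vanishes on them, so $\ah^1(\ov L_t)=0$.

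Next take rational ample $\ov D',\ov D''$ close to $\ov D$, with $\ov D-\ov D'$ and $\ov D''-\ov D$ ample. Multiplication by small sections places $\ah^0(\ov L_t)$ between $\ah^0(m\ov D')$ and $\ah^0(m\ov D'')$ for a suitably divisible $m=t+O(1)$. The last formula therefore follows from the arithmetic Hilbert--Samuel theorem (\cite{GS2}, \cite{Zh}).

(3) By the continuity of $\avol$, there is a rational big $\ov D'$ with $\ov D-\ov D'$ ample. Multiply a power of a small section of a multiple of $\ov D'$ by a section given by (2).
\end{proof}

We also need the following remark. Suppose that a bounded complex on $\XXX$ has coherent cohomology supported on finitely many fibers. Then its twist by $L_t$ has hypercohomology of order $e^{O(t^d)}$. By \cite[Lemma~1.3.3]{Mo}, kernels and cokernels of this order affect the terms of \eqref{eq:def} by $O(t^d)$. This applies to the cone of $\OOO_\XXX\to R\pi_*\OOO_{\XXX'}$ for a morphism of models $\pi:\XXX'\to\XXX$, and gives
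\begin{equation}\label{eq:model}
\ah^q(\pi^*\ov L_t)\approx\ah^q(\ov L_t).
\end{equation}

\subsection{Generation by a bounded number of sections}

We set $r:=3d+4$.

\begin{Lemma}\label{lem:gen}
Let $\ov B$ be a rational ample divisor on $\XXX$. There is $m_0$ such that, for all large multiples $m$ of $m_0$, there are $s_1,\dots,s_r\in H^0(\XXX,mB)$ without common zeros on $\XXX$ which satisfy, on $X(\CC)$,
\[
m^{-O(1)}\leq\max\nolimits_i|s_i|\leq m^{O(1)},\qquad|\nabla s_i|\leq m^{O(1)}.
\]
\end{Lemma}

\begin{proof}
Let $Y\subseteq\XXX$ be closed, with irreducible components $Y_j$. Choose sections $u_j$ of one multiple of $B$ such that $u_j$ vanishes identically on $Y_i$ exactly when $i\neq j$. Choose sections $w_j$ of another multiple, of supremum norm $<1$, with $w_j|_{Y_j}\neq0$. For large $N$, the section $\sum_ju_jw_j^N$ has norm $<1$ and vanishes identically on no $Y_j$. As $\dim\XXX=d+1$, repeating this gives $d+2$ small sections without common zeros. Suitable powers of them are $s_1,\dots,s_{d+2}$.

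For the lower bound, take independent standard Gaussian vectors $\sigma_0,\dots,\sigma_d$ in the Hilbert space $H^0(X(\CC),mB)$. By Markov's inequality and Lemma~\ref{lem:linear}~(1), there is a constant $a$ such that, with probability at least $1/2$, all $|\sigma_i|$ and $|\nabla\sigma_i|$ are bounded by $m^a$. The Bergman function of $m\ov B$ is at least $1$ for large $m$ \cite[Chapter~4]{MM}. So, at a given point, $\max_i|\sigma_i|\leq2\epsilon$ has probability at most $(2\epsilon)^{2d+2}$. There is an $\epsilon m^{-a}$-net in $X(\CC)$ with $O(\epsilon^{-2d}m^{2ad})$ points. Taking $\epsilon=m^{-ad-1}$, we find $\sigma_i$ which obey the above bounds and satisfy $\max_i|\sigma_i|\geq\epsilon$ everywhere.

The real and imaginary parts of the $\sigma_i$ lie in $H^0(\XXX,mB)\otimes\RR$. By Lemma~\ref{lem:linear}~(2), they are exponentially close to lattice points. These points are the remaining $2d+2$ sections. The bound on $\nabla s_i$ follows from Lemma~\ref{lem:linear}~(1).
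\end{proof}

\section{Continuity of the higher volume functions}

In this section we compute $\ah^q$ by a complex of sections of ample line bundles, and deduce Theorems~\ref{thm:cont} and~\ref{thm:hodge}.

\subsection{Koszul resolutions}

Let $\ov L_t$ be a linear family of slope $\ov D$ on $\XXX$. Let $\ov B$ be a rational ample divisor with $\ov D+\ov B$ ample. Take $m=m_0\lfloor t/m_0\rfloor$ and $s=(s_1,\dots,s_r)$ as in Lemma~\ref{lem:gen}. Exterior multiplication by $s$ gives an exact sequence
\[
0\to L_t\to\KKK^0\to\cdots\to\KKK^{r-1}\to0,\qquad
\KKK^j=(L_t+(j+1)mB)\otimes\textstyle\bigwedge^{j+1}\ZZ^r.
\]
By Lemma~\ref{lem:linear}, the lattices $C^j:=H^0(\XXX,\KKK^j)$ with their $L^2$-norms form a good complex.

\begin{Proposition}\label{prop:res}
We have $\ah^q(\ov L_t)\approx\ah^q(C)$ for all $q$.
\end{Proposition}

\begin{proof}
Consider a bounded double complex with total differential $\dd=\dd_1+\dd_2$, and let $\theta$ be a contraction of $\dd_1$. Then $\nu=\dd_2\theta+\theta\dd_2$ has bidegree $(-1,1)$, so it is nilpotent. Since $\dd\theta+\theta\dd=1+\nu$ commutes with $\dd$,
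\begin{equation}\label{eq:contract}
\theta(1+\nu)^{-1}\ \text{ is a contraction of }\dd.
\end{equation}

Let $T$ be the total complex of $A^{0,\bullet}(\KKK^\bullet)$. We apply \eqref{eq:contract} to the cones of the two maps
\[
A^{0,\bullet}(L_t)\longrightarrow T\longleftarrow C\otimes\CC .
\]
For the first, $\theta$ is interior multiplication by $\bar s/|s|^2$. Both $\theta$ and $\nu$ are bundle maps, and they are moderate by Lemma~\ref{lem:gen}. For the second, $\theta$ consists of the Bergman projection and $\bar\partial^*\square^{-1}$. It has norm at most $1$ by Lemma~\ref{lem:linear}~(2), so $\nu$ is again moderate.

Thus both cones have moderate contractions. It follows that $A^{0,\bullet}(L_t)$ and $C\otimes\CC$ are homotopy equivalent, by maps and homotopies of norm at most $M=t^{O(1)}$. On cohomology, this equivalence is the complexification of the isomorphism $H^q(\XXX,L_t)\simeq H^q(C)$ given by the acyclic resolution $\KKK$. So the first three terms of \eqref{eq:def} agree for the two complexes, up to $O(t^d\log t)$.

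It remains to compare $\tau^q$. By the min-max principle, $\mu_i^q$ is the least $\mu$ with the following property: in some subspace of codimension $<i$ of the exact elements of degree $q$, every $w$ has a primitive of norm at most $\mu\|w\|$. Let $f,g$ be the two equivalences, with $1-gf=\dd h+h\dd$. If $w$ is exact and $a$ is a primitive of $f(w)$, then $g(a)+h(w)$ is a primitive of $w$. Hence $\mu_i\leq M^2\mu_i'+M$, where $\mu_i$ refers to either complex and $\mu'_i$ to the other. By Lemma~\ref{lem:linear}~(1), only $O(t^d)$ of these numbers exceed $1$. So the two values of $\tau^q$ differ by $O(t^d\log t)$.
\end{proof}

\subsection{Proof of the continuity}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
\textbf{Step 1} (definition for model divisors).
By Proposition~\ref{prop:res} and Lemma~\ref{lem:cocycle}, $(d+1)!\,t^{-d-1}\ah^q(\ov L_t)$ is bounded for every linear family. Let $b^q(\ov L_\bullet)$ be its class in $\mathfrak B$.

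Consider two families $\ov L_{1,t},\ov L_{2,t}$ of slopes $\ov D_1,\ov D_2$, with $\ov D_2-\ov D_1$ big. Let $\ov B$ be rational and ample, with both $\ov D_i+\ov B$ ample. By Lemma~\ref{lem:linear}~(3), $L_{2,t}-L_{1,t}$ has a non-zero small section. It defines an injection between the two Koszul complexes formed with the same $s$. Lemmas~\ref{lem:inject} and~\ref{lem:linear}~(2) yield
\begin{equation}\label{eq:lip}
\|b^q(\ov L_{2,\bullet})-b^q(\ov L_{1,\bullet})\|\leq
2^r\max_{1\leq j\leq r}\adeg\big((\ov D_2+j\ov B)^{d+1}-(\ov D_1+j\ov B)^{d+1}\big).
\end{equation}
The right-hand side is continuous in $\ov B$, so the rationality of $\ov B$ can be dropped.

Compare two families of slope $\ov D$ with one of slope $\ov D+\epsilon\ov B$, and let $\epsilon\to0$. This shows that $b^q(\ov L_\bullet)$ depends only on $\ov D$, and we denote it by $b^q(\ov D)$. By \eqref{eq:model}, it is independent of the model. Properties (1) and (2) are clear.

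\textbf{Step 2} (the estimate for model divisors).
Suppose that the five divisors in (3) lie on one model. Adding a small ample divisor to each, we may assume that they are ample and that $\ov E\pm(\ov D-\ov D')$ are big. Apply \eqref{eq:lip} with $\ov D_2=\ov D+\ov E$, with $\ov D_1=\ov D$ or $\ov D'$, and with $\ov B+\ov B'$ in place of $\ov B$.

The divisors $\ov P_i=\ov D_i+j(\ov B+\ov B')$ and $r\ov T-\ov P_i$ are nef, and $2\ov E-(\ov D_2-\ov D_1)$ is pseudo-effective. Hence, by \cite[Proposition~4.5.4]{Mo},
\[
\adeg(\ov P_2^{d+1}-\ov P_1^{d+1})=\sum_{i=0}^d\adeg\big((\ov D_2-\ov D_1)\cdot\ov P_1^i\cdot\ov P_2^{d-i}\big)
\leq2(d+1)r^d\,\adeg(\ov T^d\cdot\ov E).
\]
So (3) holds with $C_d=2^{r+2}(d+1)r^d$.

\textbf{Step 3} (adelic divisors).
Take $\ov D_\delta$ as in \ref{CT:approx}. The number $\adeg(\ov T^d\cdot\ov F)$ depends only on the generic fiber $T$. So Step~2, with $\ov E=(\delta+\delta')\ov F$, gives
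\[
\|b^q(\ov D_\delta)-b^q(\ov D_{\delta'})\|=O(\delta+\delta').
\]
We set $b^q(\ov D):=\lim_{\delta\to0}b^q(\ov D_\delta)$. The same estimate, applied to two systems of approximations, shows that the limit is independent of all choices. Property (2) passes to the limit.

For (3), add a small ample divisor to each of the five divisors and approximate them as in \ref{CT:approx}. Apply Step~2 with $\ov E_\delta+2\delta\ov F$ in place of $\ov E$, and pass to the limit.

By construction, $b^q$ is determined through (3) by its values on rational model divisors. This proves uniqueness. On those divisors $b^0=\avol$, by Lemma~\ref{lem:linear}~(1) and \cite[Theorem~5.1.1]{Mo}. By continuity, $b^0=\avol$ in general.
\end{proof}

\subsection{Proof of the Hodge index formula}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
By continuity, it suffices to prove the two identities for model divisors. Proposition~\ref{prop:res} and Lemmas~\ref{lem:cocycle} and~\ref{lem:linear} give
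\[
\sum_q(-1)^qb^q(\ov D)=\sum_{j=1}^{r}(-1)^{j-1}\binom rj\adeg\big((\ov D+j\ov B)^{d+1}\big).
\]
This equals $\adeg(\ov D^{d+1})$, because the $r$-th difference of a polynomial of degree $d+1<r$ is zero.

For the duality, take a model on which $\Omega^d_X$ extends to a line bundle $\omega$, metrized by the K\"ahler metric. A non-zero integer multiple of the canonical isomorphism on the generic fiber extends to a map from $\omega[d]$ to the dualizing complex of $\XXX/\ZZ$. Its cone is supported on finitely many fibers. So Grothendieck duality holds for $\omega$ up to groups of order $e^{O(t^d)}$, as in Subsection~\ref{subsec:linear}. It pairs $H^q(L_t)_{\fr}$ with $H^{d-q}(\omega-L_t)_{\fr}$, and $H^q(L_t)_{\tor}$ with $H^{d+1-q}(\omega-L_t)_{\tor}$. The Hodge star operator shows that the first pairing respects the norms up to a constant factor, and that $\tau^q(\ov L_t)=\tau^{d+1-q}(\ov\omega-\ov L_t)$. Thus
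\[
\ah^q(\ov L_t)\approx\ah^{d+1-q}(\ov\omega-\ov L_t),
\]
and the family $\ov\omega-\ov L_t$ has slope $-\ov D$.

Finally, $b^q$ vanishes on ample divisors for $q\geq1$, by Lemma~\ref{lem:linear}~(2). Rescaling the metric by a constant changes neither the group $H^q$ nor $\tau^q$. So $b^q(\ov A-(0,c[\infty]))=0$ for $\ov A$ ample, $c\in\RR$ and $q\geq2$. Both vanishing statements now follow from \ref{CT:approx} and Theorem~\ref{thm:cont}~(3).
\end{proof}

\section{Envelopes and nefness}

This section reduces nefness to a property of sections at each place, together with the equality $\avol=\avol_\chi$. Higher volumes are not used here.

\subsection{Continuity of envelopes}

Let $\ov D$ be an adelic divisor and $v$ a place. For $s\in H^0(X_v,mD)$, let $|s|$ be its pointwise norm on $X_v^{\an}$ with respect to $mg_v$, and let $\|s\|=\sup|s|$. We define
\[
\Psi_{\ov D}(x):=\sup\Big\{\tfrac1m\log|s|(x)\ \Big|\ m\geq1,\ s\in H^0(X_v,mD),\ \|s\|\leq1\Big\}\leq0 .
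\]
Rescaling powers of $s$ shows that $|s|\leq\|s\|e^{m\Psi_{\ov D}}$ for every $s$. We say that $\ov D$ \emph{peaks densely at $v$} if $\sup_W\Psi_{\ov D}=0$ for every non-empty open set $W\subseteq X_v^{\an}$.

\begin{Lemma}\label{lem:mono}
If $\ov A$ is ample and $W$ is open, then $\sup_W\Psi_{\ov D+\ov A}\geq\sup_W\Psi_{\ov D}$.
\end{Lemma}

\begin{proof}
Multiplication of sections gives $\Psi_{\ov D+\ov A}\geq\Psi_{\ov D}+\Psi_{\ov A}$. If $\ov A$ is rational, then $\Psi_{\ov A}=0$. This follows from global generation for finite $v$, and from the Bergman function for $v=\infty$. In general, $\ov A$ is a rational ample divisor plus an arbitrarily small non-negative combination of fixed effective divisors. So $\Psi_{\ov A}=0$ on a dense set. This suffices, because $\Psi_{\ov D}$ is lower semicontinuous.
\end{proof}

At finite places we need the continuity of $\Psi$. This is proved in \cite{BFJ} for residue characteristic zero, and in \cite{FGK} for mixed characteristic under a resolution hypothesis. We give an unconditional proof. It combines Berkovich's homotopy $x\mapsto x_\varrho$ \cite[Chapter~6]{Bk} with differentiation of sections (cf.\ \cite{EKL}). It also uses a volume count in the spirit of the energy estimates of \cite{BJ}.

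\begin{Theorem}\label{thm:env}
If $v$ is finite and $D$ is an ample $\QQ$-divisor, then $\Psi=\Psi_{\ov D}$ is continuous on $X_v^{\an}$.
\end{Theorem}

\begin{proof}
Fix a point of $X_v^{\an}$. Replacing $D$ by a multiple, we may assume that $L=\OOO(D)$ has a section $\sigma$ such that $V=\{\sigma\neq0\}$ contains this point and has \'etale coordinates $z_1,\dots,z_d$. We identify $H^0(X_v,mL)$ with a space of functions on $V$, by writing $s=f\sigma^m$. Replacing $\sigma$ by a power, we may also assume the following for $\partial_i=\partial/\partial z_i$: we have $z_i\sigma\in H^0(X_v,L)$, and for each local equation $u$ of $\sigma$ on $X_v$, both the derivation $u\partial_i$ and the function $\partial_iu$ are regular.

Let $\Omega\subseteq V^{\an}$ be a compact neighborhood of our point, and let $\delta>0$. Put $f_\alpha=\partial^\alpha f/\alpha!$ and $s_\alpha=f_\alpha\sigma^{m+|\alpha|}$.

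\begin{Claim}\label{claim:diff}
There is $C$, depending on $\delta$ but not on $m$, $s$ or $\alpha$, such that $s_\alpha$ is a global section of $(m+|\alpha|)L$ and $\|s_\alpha\|\leq e^{2\delta m}C^{|\alpha|}\|s\|$.
\end{Claim}

\begin{proof}
By the density theorem \cite[Subsection~3.3]{Mo}, the metric of $L$ is within a factor $e^\delta$ of the metric given by some $\LLL+a\VVV$ on a normal model over $O_v$. Here $\LLL$ extends $L$, $\VVV$ is a vertical Cartier divisor and $a\in\RR$. Let $\|\cdot\|'$ denote the corresponding norms.

Cover the model by finitely many affine open sets on which $\sigma$ and $\VVV$ have equations $u$ and $w$. A section of $m\LLL+l\VVV$ is locally $f=hu^{-m}w^{-l}$ with $h$ regular, and
\[
\partial_if=\big(u\partial_ih-mh\,\partial_iu-lh\,u\,\partial_iw/w\big)\,u^{-m-1}w^{-l}.
\]
Since $m$ and $l$ are integers, a fixed power of $\varpi$ clears all denominators in the bracket. Taking $l=\lfloor ma\rfloor$, we obtain $\|(\partial_if)\sigma^{m+1}\|'\leq C_0\|s\|'$ with $C_0$ independent of $m$. Iterate this, and note that $|1/\alpha!|$ grows at most exponentially in $|\alpha|$.
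\end{proof}

For $x\in\Omega$ and $0\leq\varrho<C^{-1}\min_\Omega|\sigma|$, set
\[
|f(x_\varrho)|:=\max\nolimits_\alpha|f_\alpha(x)|\varrho^{|\alpha|}.
\]
By the claim, the terms on the right tend to $0$ locally uniformly in $(x,\varrho)$. By Gauss's lemma, the formula defines a multiplicative seminorm. So it defines a point $x_\varrho\in V^{\an}$, which depends continuously on $(x,\varrho)$ and equals $x$ for $\varrho=0$.

Fix $\varrho>0$ so small that $\log|\sigma|$ differs by at most $\delta$ at $x$ and $x_\varrho$, for all $x\in\Omega$. Then $|s|(x)\leq e^{\delta m}|s|(x_\varrho)$. On the other hand, Claim~\ref{claim:diff} and $\Psi\leq0$ give
\[
|s|(x_\varrho)\leq e^{\delta m}\max_\alpha|s_\alpha|(x)\Big(\frac{\varrho}{|\sigma|(x)}\Big)^{|\alpha|}\leq e^{3\delta m}e^{m\Psi(x)}\|s\|.
\]
Thus $|\Psi(x_\varrho)-\Psi(x)|\leq3\delta$ on $\Omega$. As $\delta$ is arbitrary, the theorem follows from the next claim.

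\begin{Claim}
The function $x\mapsto\Psi(x_\varrho)$ is continuous on $\Omega$.
\end{Claim}

\begin{proof}
Consider finite maxima of the functions $\frac1m\log|s|$ with $\|s\|\leq1$. Since $L$ is ample, one such maximum $\psi_0$ is bounded. Let $\mathcal F$ be the set of those which are $\geq\psi_0$. It is a directed family of continuous functions with supremum $\Psi$. For $\psi\in\mathcal F\cup\{0\}$, let $\Lambda_m(\psi)\subseteq H^0(X_v,mL)$ be the unit ball of the norm $\|s\|_\psi=\sup|s|e^{-m\psi}$. These $O_v$-lattices increase with $\psi$, and
\begin{equation}\label{eq:index}
\log[\Lambda_m(0):\Lambda_m(\psi_0)]=O(m^{d+1}).
\end{equation}

Fix $c>0$. Suppose that $\psi\leq\psi'$ in $\mathcal F$, and that $\psi'(x_\varrho)>\psi(x_\varrho)+c$ for some $x\in\Omega$. Choose $s\in H^0(X_v,nL)$ such that $|s|\leq e^{n\psi'}$, with equality at $x_\varrho$. Let $k$ be a multiple of $n$. For a polynomial $p$ over $K_v$ of degree at most $k$, with Gauss norm $|p|$, set
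\[
s_p:=s^{Nk/n}\,p(z)\,\sigma^k\in H^0(X_v,mL),\qquad m=(N+1)k.
\]
There is $C_1$, independent of $\psi,\psi',x,s$ and $N$, such that
\[
\|s_p\|_{\psi'}\leq e^{C_1k}|p|,\qquad \|s_p\|_\psi\geq e^{(cN-C_1)k}|p|.
\]
The first inequality uses $\psi'\geq\psi_0$. For the second, evaluate at $x_\varrho$. Recovering $p$ from its Taylor expansion at $z(x)$ shows that $|p(z)(x_\varrho)|\geq e^{-O(k)}|p|$, uniformly in $x\in\Omega$.

Take $N$ with $cN\geq2C_1+1$. Then the two norms differ by a factor at least $e^k$ on a subspace of dimension $\binom{k+d}{d}$. Hence
\[
\log[\Lambda_m(\psi'):\Lambda_m(\psi)]\geq c'm^{d+1}
\]
for all large and divisible $m$, with $c'>0$ independent of $\psi$ and $\psi'$.

By \eqref{eq:index}, a chain of such steps has bounded length. So there is $\psi\in\mathcal F$ with $\psi(x_\varrho)\leq\Psi(x_\varrho)\leq\psi(x_\varrho)+c$ for all $x\in\Omega$. Our function is therefore a uniform limit of continuous functions.
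\end{proof}

This completes the proof of the theorem.
\end{proof}

\subsection{Sufficient conditions for nefness}\label{subsec:suff}

Let $\ov D$ be an adelic divisor, and write $D=\sum a_iD_i$ with distinct prime divisors $D_i$. For the rest of the article, we fix a model $\XXX_0$ which carries effective integral divisors $\ov D_i$ over the $D_i$ and an integral ample divisor $\ov H$.

\begin{Proposition}\label{prop:relnef}
If $\ov D$ peaks densely at every place, then $D$ is nef, and $\ov D+\eta\ov H$ is relatively nef for all $\eta>0$.
\end{Proposition}

\begin{proof}
At $\infty$, each $g_\infty+\frac2m\log|s|$ is a plurisubharmonic weight for $D$ on the components where $s\neq0$. The upper semicontinuous regularization of the supremum of these weights is $g_\infty$, because $\ov D$ peaks densely. So $g_\infty$ is plurisubharmonic. Since it is of $C^0$-type, $D$ is nef.

Choose an ample $\ov A$ on $\XXX_0$ such that $D+A$ is a $\QQ$-divisor and $\eta\ov H-\ov A$ is ample. Let $v$ be finite. By Lemma~\ref{lem:mono} and Theorem~\ref{thm:env}, $\Psi_{\ov D+\ov A}=0$. By compactness, for each $\epsilon>0$ there are $s_0,\dots,s_N\in H^0(X_v,m(D+A))$ with $e^{-\epsilon m}\leq\max_i|s_i|\leq1$. Pull back $\OOO(1)$ from $\PP^N_{O_v}$ to a model on which $(s_0:\dots:s_N)$ is a morphism. This gives a relatively nef model of $D+A$, whose Green function is within $2\epsilon$ of the given one. Thus $\ov D+\ov A$ is relatively nef, and so is $\ov D+\eta\ov H$.
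\end{proof}

For relatively nef divisors, the next lemma is contained in \cite{Ik} and \cite{Ba}.

\begin{Lemma}\label{lem:height}
If $D$ is nef and big and $\avol_\chi(\ov D)=\avol(\ov D)$, then $\adeg(\ov D|_x)\geq0$ for every closed point $x\in X$.
\end{Lemma}

\begin{proof}
Adding $(0,c[\infty])$ with $c>0$ increases $\avol_\chi$ by $c(d+1)[K:\QQ]\operatorname{vol}(D)/2$. It increases $\avol$ by at most the same amount \cite[Proposition~5.1.2]{Mo}. So we may assume that $\avol_\chi(\ov D)=\avol(\ov D)>0$.

Under these hypotheses, \cite[Theorem~7.3.3]{Mo} states that the asymptotic multiplicity of $\ov D$ at $x$ is zero. That is, for every $\epsilon>0$ there are arbitrarily large $m$ and $\phi\neq0$ such that $m\ov D+\widehat{(\phi)}\geq0$ and $mD+(\phi)$ has multiplicity at most $\epsilon m$ at $x$. Regard $\phi$ as a section of $\lceil mD\rceil$, metrized by $m\ov D+\sum(\lceil ma_i\rceil-ma_i)\ov D_i$. It has norm at most $1$ at every place, and vanishes at $x$ to order $n\leq\epsilon m+O(1)$.

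Fix local parameters at $x$ over $K(x)$. Fix also local equations of the $D_i$, which give a frame $e_m$ of $\lceil mD\rceil$ near $x$. Let $a\in K(x)$ be a non-zero Taylor coefficient of order $n$ of $\phi/e_m$. For all places $w$ of $K(x)$ outside a fixed finite set $\Sigma$, the parameters identify a neighborhood of $x$ with the open unit polydisc, and $|e_m|_w$ is constant there. Hence $|a|_w|e_m|_w(x)\leq1$.

Given $\delta>0$, choose for $w\in\Sigma$ a polydisc of radius $\varrho<1$ on which $\log|e_m|_w$ varies by at most $\delta m+O(1)$. Cauchy's inequality gives $|a|_w|e_m|_w(x)\leq\varrho^{-n}e^{\delta m+O(1)}$. By the product formula,
\[
m\,\adeg(\ov D|_x)\geq-C\big(\delta m+n\log(1/\varrho)\big)-O(1),
\]
with $C$ independent of $\delta$ and $\epsilon$. Divide by $m$, and let $m\to\infty$, $\epsilon\to0$ and $\delta\to0$, in this order.
\end{proof}

\begin{Lemma}\label{lem:weak}
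If $\ov D+\eta\ov H$ is nef for all $\eta>0$, then $\ov D$ is weakly nef. A weakly nef $\ov D$ is nef if $D$ is ample, or if $\ov D$ comes from a model.
\end{Lemma}

\begin{proof}
For a fixed generic fiber, nefness is preserved by uniform limits at finitely many places. Given an ample $\ov A$, choose $c\gg1$ and a nef $\ov G$ with $G=cA-H$. Then $\ov D+\ov A$ is such a limit of the nef divisors $\ov D+\eta\ov H+\eta\ov G+(1-c\eta)\ov A$. If $D$ is ample, take $G=cD-H$ and use $(\ov D+\eta\ov H+\eta\ov G)/(1+c\eta)$. On a fixed model, relative nefness at the finite places is tested on vertical curves \cite[Proposition~2.1.7]{Mo}, so nefness is a closed condition there.
\end{proof}

\section{Characterization of nef adelic divisors in arbitrary dimension}

We now prove Theorems~\ref{thm:num} and~\ref{thm:coh}. In both cases, the main task is to verify the hypothesis of Proposition~\ref{prop:relnef}.

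\subsection{Numerical characterization}

\begin{proof}[Proof of Theorem~\ref{thm:num}]
The implication (1) $\Rightarrow$ (2) is the generalized Hodge index theorem, and (2) $\Rightarrow$ (3) is clear. Assume (3).

We first show that $\ov D+\eta\ov H$ peaks densely at $v$, for every $\eta>0$ and every place $v$. Suppose instead that $\Psi_{\ov D+\eta\ov H}\leq-2c<0$ on a non-empty open set $W$. Choose a non-zero vertical model divisor $\ov V=(0,f[v])$ with $f\geq0$ supported in $W$. For finite $v$, it exists on a normalized blowing-up of $\XXX_0$ along a vertical ideal, since model functions are dense and stable under maxima \cite[Section~3]{Mo}.

The model of $\ov V$ carries an ample divisor with generic fiber $H$. Let $\ov H'$ be a convex combination of this divisor and $\ov H$, close to $\ov H$. Then $\ov H'$ is ample on this model, and $\Psi_{\ov D+\eta\ov H'}\leq-c$ on $W$. By Lemma~\ref{lem:mono}, $\Psi_{\ov D+a\ov H'}\leq-c$ on $W$ for $0<a<\eta$. So every non-zero section of a multiple of $D+aH$ attains its maximal norm outside $W$. Adding $b\ov V$ with $b\geq0$ therefore changes no supremum norm, and
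\begin{equation}\label{eq:flat}
\avol(\ov D+a\ov H'+b\ov V)=\avol(\ov D+a\ov H')\qquad(0<a<\eta,\ b\geq0).
\end{equation}

Choose $b_0>0$ such that $\ov H''=\ov H'+b_0\ov V$ is ample. By (3), both sides of \eqref{eq:flat} are polynomials in $a>0$ when $b=b_0a$. So they agree for all $a>0$. Dividing by $a^{d+1}$ and letting $a\to\infty$, we get $\avol(\ov H'')=\avol(\ov H')$. But $\ov V$ is non-zero, effective and vertical, so
\[
\avol(\ov H'')-\avol(\ov H')=b_0\sum_{i=0}^d\adeg\big(\ov V\cdot(\ov H')^i\cdot(\ov H'')^{d-i}\big)>0 .
\]
This is a contradiction.

By Proposition~\ref{prop:relnef}, $\ov D+\eta\ov H$ is relatively nef and $D+\eta H$ is ample for all $\eta>0$. In particular, the height function of $\ov D+\ov H$ is bounded below. The height function of $\ov H$ has a positive lower bound, so $\ov D+\eta\ov H$ is nef for $\eta\gg1$. The two polynomials
\[
\avol(\ov D+\eta\ov H)\quad\text{and}\quad\avol_\chi(\ov D+\eta\ov H)=\adeg\big((\ov D+\eta\ov H)^{d+1}\big)
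\]
thus agree for large $\eta$, and hence for all $\eta>0$. Lemmas~\ref{lem:height} and~\ref{lem:weak} now give (1).
\end{proof}

\subsection{Cohomological characterization}

To produce sections which peak near a point, we extend jets of high order by means of a Koszul complex, as in H\"ormander \cite{Ho}. The complex is built from sections of $D$ itself. All its terms then lie on the ray spanned by $\ov D$, which is why no perturbation is needed.

\begin{proof}[Proof of Theorem~\ref{thm:coh}]
If $\ov D$ is weakly nef, the vanishing follows from Theorems~\ref{thm:cont} and~\ref{thm:hodge}. Conversely, assume that $b^q(\ov D)=0$ for all $q\geq1$. Take $\ov D_\delta$ and $\ov F$ as in \ref{CT:approx}. By Theorem~\ref{thm:cont},
\begin{equation}\label{eq:small}
\avol^q(\ov D_\delta)=O(\delta)\qquad(q\geq1).
\end{equation}

On a model $\XXX$ which dominates $\XXX_0$, write $\ov D_\delta=\sum_lc_l\ov G_l$. Here the $\ov G_l$ are the $\ov D_i$ together with some effective, integral and vertical divisors. Set
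\[
\ov L_t=\sum\nolimits_l\lfloor tc_l\rfloor\ov G_l,\qquad \ov G=\sum\nolimits_l\ov G_l.
\]
The generic fiber of $\ov L_t$ is $\lfloor tD\rfloor$, which does not depend on $\delta$. For positive integers $k$ and $n$,
\begin{equation}\label{eq:round}
t\ov D_\delta-\ov G\leq\ov L_t\leq t\ov D_\delta,\qquad k\ov L_n\leq\ov L_{kn}\leq k(\ov L_n+\ov G).
\end{equation}

Under either hypothesis, $D$ is big. Fix $n$ such that the sections of $\lfloor nD\rfloor$ contain a system of parameters at a general geometric point. If $\ov D$ is big, we also arrange that $n(\ov D-3\kappa\ov F)+\widehat{(\phi)}\geq0$ for some $\kappa>0$ and some $\phi\neq0$. Let $0<\epsilon<1/d$, and set $k=\lfloor\epsilon t/n\rfloor$.

\medskip
\textbf{Step 1} (we have $\dim H^q(X,\lfloor tD\rfloor)=o(t^d)$ for $q\geq1$).
If $D$ is nef, this is standard \cite{Ku}. Suppose that $\ov D$ is big, and let $\delta\leq\kappa$. The family $\ov L_t^+=\ov L_t+\ov L_{kn}+\ov G$ has slope $(1+\epsilon)\ov D_\delta$. Multiplication by $\phi^k$ gives a homomorphism
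\[
H^q(\XXX,L_t)_{\fr}\longrightarrow H^q(\XXX,L_t^+)_{\fr}
\]
of norm at most $e^{-\kappa nk}$.

On $X$, the divisor of this section is a sum of $O(k)$ prime divisors from a fixed finite set. On each of them, the line bundles that occur have cohomology of dimension $O(t^{d-1})$. So the kernel of our map has rank $O(\epsilon t^d)$, with a constant independent of $\delta$ and $\epsilon$.

Let $Q$ be the coimage with the quotient norm, and $I$ the image with the induced norm. By \eqref{eq:RR},
\[
\kappa nk\cdot\rank I\leq\adeg(I)-\adeg(Q)\lesssim\ah^0(I)+\ah^1(Q)\leq\ah^q(\ov L^+_t)+\ah^{q+1}(\ov L_t).
\]
Together with \eqref{eq:small}, this gives $\limsup_t t^{-d}\dim H^q(X,\lfloor tD\rfloor)=O(\epsilon+\delta/\epsilon)$. Let $\delta\to0$ and then $\epsilon\to0$.

\medskip
\textbf{Step 2} (there are few local obstructions).
For a hermitian line bundle $\ov M$ and $\lambda>0$, we define a number $N_v^q(\ov M,\lambda)$ as follows.
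\begin{itemize}
\item For $v=\infty$, it is the least codimension of a subspace of the $\bar\partial$-closed $(0,q)$-forms in which every $\omega$ has a primitive of norm at most $e^\lambda\|\omega\|$.
\item For finite $v$, it is the least number of generators of $\gamma_\lambda H^q(\XXX\otimes O_v,M)$, where $\gamma_\lambda$ is the first power of $\varpi$ with $|\gamma_\lambda|\leq e^{-\lambda}$.
\end{itemize}
In both cases, \eqref{eq:def} gives
\[
N_v^q(\ov M,\lambda)\leq\rank_\ZZ H^q(\XXX,M)+\ah^q(\ov M)/\lambda.
\]
For $0\leq j\leq d$, the family $\ov M_j=\ov L_t-j\ov L_{kn}$ has slope $(1-j\epsilon)\ov D_\delta$. We claim that, for fixed $\delta$ and $\epsilon$,
\begin{equation}\label{eq:few}
N_v^q(\ov M_j,4\delta t)=o(t^d)\qquad(q\geq1).
\end{equation}

Let $\ov M'_j$ be the same family formed with $\delta'<\delta$, on a model $\pi:\XXX'\to\XXX$. The two families have the same generic fiber, and their metrics at $v$ differ by a factor at most $e^{\delta t+O(1)}$. For large $t$, this implies
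\[
N_v^q(\ov M_j,4\delta t)\leq N_v^q(\ov M'_j,\delta t).
\]
This is clear for $v=\infty$. For finite $v$, multiplication by a fixed non-zero integer on $\OOO_\XXX$ factors through $R\pi_*\OOO_{\XXX'}$. Hence multiplication by $\gamma_{2\delta t+O(1)}$ on the cohomology of $M_j$ factors through that of $M_j'$, and the inequality follows.

The generic fiber of $M_j$ differs from $\lfloor(1-j\epsilon)tD\rfloor$ by a bounded divisor. So Step~1 and \eqref{eq:small} give $\limsup_t t^{-d}N_v^q(\ov M'_j,\delta t)=O(\delta'/\delta)$. Letting $\delta'\to0$, we obtain \eqref{eq:few}.

\medskip
Now fix a place $v$ and a non-empty open set $W\subseteq X_v^{\an}$. Choose a general point $y\in W$ outside $\Supp(D)$. We take it to be rational over $K'$, where $K'=\CC$ if $v=\infty$, and $K'$ is a finite extension of $K_v$ otherwise. Take sections $u_1,\dots,u_d$ of $\lfloor nD\rfloor$ over $K'$ which form a system of parameters at $y$. Regard $w_i=u_i^k$ as sections of $L_{kn}$, and let
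\[
\KKK^{-d}\to\cdots\to\KKK^0=L_t,\qquad\KKK^{-j}=M_j^{\oplus\binom dj},
\]
be the Koszul complex of $w=(w_1,\dots,w_d)$.

In Steps~3 and~4 we choose a small closed polydisc $W_0$ around $y$, lying over $W\setminus\Supp(D)^{\an}$. For large $t$, we then find a section $s\neq0$ of $L_t$ on $X_v$ such that, for the metric of $\ov L_t$,
\begin{equation}\label{eq:peak}
\sup\nolimits_{W_0}|s|\geq e^{-(4d+2)\delta t-Ck}\sup|s|.
\end{equation}
The polydisc $W_0$ and the constants $C$ may depend on $\delta$ and $y$, but not on $\epsilon$ or $t$.

\medskip
\textbf{Step 3} (the place $\infty$).
Take for $W_0$ a polydisc in the coordinates $u_i$ on which the Green function of $\ov D_\delta$ varies by at most $\delta$. Let $\chi$ be a smooth function, supported in the interior of $W_0$ and equal to $1$ near $y$. Let $P$ be the space of polynomials in $u$ of degree $<k$ in each variable. It has dimension $k^d$, and its elements are sections of $L_t$ on $W_0$.

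Let $\dd$ be the total differential of $A^{0,\bullet}(\KKK^\bullet)$. On $W_0\setminus\{y\}$, exterior multiplication by $\bar w/|w|^2$ and \eqref{eq:contract} give a contraction $\Theta$ of $\dd$. It is a bundle map, of norm at most $e^{Ck}$ on the support of $\bar\partial\chi$. For $p\in P$, the element
\[
\omega=\chi p-\Theta(p\,\bar\partial\chi)
\]
is a global cocycle of degree $0$. It equals $p$ near $y$, and $\|\omega\|_{L^2}\leq e^{Ck}\sup_{W_0}|p|$. Write $\omega=\sum_j\omega_j$ with $\omega_j\in A^{0,j}(\KKK^{-j})$.

We remove the components with $j=d,\dots,1$ in turn. The top remaining component $\omega_j$ is $\bar\partial$-closed and linear in $p$. By \eqref{eq:few}, after imposing $o(t^d)$ linear conditions on $p$, it has a least primitive $\alpha$ of norm at most $e^{4\delta t}\|\omega_j\|$. We replace $\omega$ by $\omega-\dd\alpha$.

Since $k^d$ is of order $t^d$, some $p\neq0$ satisfies all the conditions. We end with a holomorphic section $s$ such that
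\[
\|s\|_{L^2}\leq e^{4d\delta t+Ck}\sup\nolimits_{W_0}|p|,
\]
and $s-p=\sum u_i^k\alpha_i$ near $y$ with $\alpha_i$ smooth. So the coefficients of $p$ are Taylor coefficients of $s$. By Cauchy's inequality, $\sup_{W_0}|p|\leq k^de^{\delta t+O(1)}\sup_{W_0}|s|$. Together with Lemma~\ref{lem:linear}~(1), this proves \eqref{eq:peak}.

\medskip
\textbf{Step 4} (a finite place).
Let $O'$ be the valuation ring of $K'$, and set $\mathcal Y=\XXX\otimes O'$. Scale the $u_i$ so that they are sections of $L_n$ on $\mathcal Y$. By \eqref{eq:round}, $\KKK$ is then a complex on $\mathcal Y$.

Let $\Gamma\subseteq\mathcal Y$ be the closure of $y$. Let $\UUU=\Spec R$ be an affine neighborhood of $\Gamma$ on which all $G_l$ are principal. Let $z_i\in R$ represent $u_i$ as a section of $L_n+G$. Then $z_i^k\in w_iR$ by \eqref{eq:round}. Moreover, $z$ is a system of parameters at $y$, and $z_i^k$ differs from $w_i$ by a unit at $y$.

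Choose $h\in R$ such that $h(y)\neq0$ and $hI_\Gamma\subseteq(z_1,\dots,z_d)$, where $I_\Gamma$ is the ideal of $\Gamma$. On $\UUU\setminus\Gamma$, the function $h^{dk}$ lies in the ideal sheaf $(w)$. So it annihilates each of the $d+1$ cohomology sheaves of $\KKK$ there. Therefore $h^{d(d+1)k}$ annihilates $\HH^0(\UUU\setminus\Gamma,\KKK)$. By the Mayer--Vietoris sequence for $\mathcal Y=\UUU\cup(\mathcal Y\setminus\Gamma)$, every multiple of $h^{d(d+1)k}$ in $\HH^0(\UUU,\KKK)=R/(w)$ lifts to $\HH^0(\mathcal Y,\KKK)$.

Let $P$ be the free $O'$-module of polynomials in $z$ of degree $<k$ in each variable. Lifting monomials, we get a linear map $\omega:P\to\HH^0(\mathcal Y,\KKK)$ such that $\omega(p)$ restricts to $h^{d(d+1)k}p$ on $\UUU$.

The cokernel of $H^0(\mathcal Y,L_t)\to\HH^0(\mathcal Y,\KKK)$ has a filtration whose graded pieces are subquotients of $H^j(\mathcal Y,\KKK^{-j})$ for $j=1,\dots,d$. Put $\gamma=\gamma_{4\delta t}$. By \eqref{eq:few} and flat base change, each graded piece, after multiplication by $\gamma$, is generated by $o(t^d)$ elements. A map from a free $O'$-module to a module with $N$ generators lifts to $(O')^N$. So it vanishes on a direct summand of corank at most $N$.

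Using this $d$ times, we find $p\in P$ with a unit coefficient, and $s\in H^0(\mathcal Y,L_t)$, such that
\[
s\equiv\gamma^dh^{d(d+1)k}p\pmod{(w)}\quad\text{on }\UUU.
\]
Let $W_0$ be a polydisc of radius $\varrho\leq1$ around $y$ in the coordinates $z$. We take it so small that it reduces into $\UUU$ and $|h|$ is constant on it. One Taylor coefficient of $s/h^{d(d+1)k}$, of order less than $dk$, has absolute value $|\gamma|^d$. Hence
\[
\sup\nolimits_{W_0}|s|\geq|\gamma|^d\,|h(y)|^{d(d+1)k}\varrho^{dk}.
\]
Write $s$ as an $O'$-linear combination of sections on $\XXX\otimes O_v$. One of them satisfies the same lower bound, and its supremum norm is at most $1$. This proves \eqref{eq:peak}.

\medskip
\textbf{Step 5} (conclusion).
By \eqref{eq:round}, the norm of $s$ with respect to $t\ov D$ is at most $e^{\delta t/2}|s|$ everywhere. On $W_0$ it is at least $e^{-\delta t/2-O(1)}|s|$. Taking $t$ to be a large integer in \eqref{eq:peak}, we obtain
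\[
\sup\nolimits_W\Psi_{\ov D}\geq-(4d+3)\delta-C\epsilon.
\]
Let $\epsilon\to0$ and then $\delta\to0$. Thus $\ov D$ peaks densely at every place. By Proposition~\ref{prop:relnef}, $D$ is nef and every $\ov D+\eta\ov H$ is relatively nef.

On rational model divisors, \eqref{eq:RR} gives $0\leq\avol-\avol_\chi\leq\avol^1$. This extends to integrable divisors by Theorem~\ref{thm:cont} and the continuity of $\avol_\chi$ \cite[Theorem~5.2.2]{Mo}. So $\avol_\chi(\ov D)=\avol(\ov D)$. Lemmas~\ref{lem:height} and~\ref{lem:weak} now show that $\ov D$ is weakly nef.
\end{proof}

\subsection{Examples}

We close with two examples which explain the form of Theorems~\ref{thm:coh} and~\ref{thm:num}.

\begin{Example}\label{ex:cancel}
On $\PP^2_\ZZ$, let $\ov A$ be the line at infinity with the Green function $1+\log\max\{1,\|z\|^2\}$, where $z\in\CC^2$. It is nef and big. Let $\beta\geq0$ be a non-zero smooth function supported in $[-2,-1]$ and symmetric about $-3/2$. Set
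\[
f=\beta(\log\|z\|^2),\qquad \ov D=\ov A+(0,f[\infty]).
\]
By the maximum principle on the unit ball, $\ov D$ and $\ov A$ define the same supremum norms. So $\avol(\ov D)=\avol(\ov A)=\adeg(\ov A^3)$. Since $c_1(\ov A)=0$ on the open unit ball, there is a constant $c>0$ such that
\[
\adeg(\ov D^3)-\adeg(\ov A^3)=\frac12\int f\,(dd^cf)^2=c\int_\RR\beta\cdot\big((\beta')^2\big)'=-c\int_\RR(\beta')^3 .
\]
The last integral vanishes by symmetry. Thus $\ov D$ is big and integrable, and $\adeg(\ov D^3)=\avol(\ov D)$. But $\ov D$ is not nef, because $f$ is not plurisubharmonic on the ball. By Theorems~\ref{thm:hodge} and~\ref{thm:coh}, $\avol^1(\ov D)=\avol^2(\ov D)>0$.
\end{Example}

\begin{Example}\label{ex:psef}
Let $d\geq2$ and $X=\PP^1\times\PP^{d-1}$. Let $f\geq0$ be a non-constant, smooth and conjugation invariant function on $\PP^1(\CC)$, and let $\ov D$ be the pull-back of $(0,f[\infty])$. Then $\ov D$ is effective and is not weakly nef.

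Write $\ov D=\ov A-\ov B$ with $\ov A,\ov B$ nef and pulled back from $\PP^1$. Apply Theorem~\ref{thm:cont}~(3) with $\ov A'=\ov B'=0$ and $\ov E=\ov A+\ov B$. The right-hand side is an intersection of at least three divisors pulled back from a curve, so it is zero. Hence $\avol^q(\ov D)=0$ for all $q$.
\end{Example}

\end{document}
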